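\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\JJ}{\mathcal J}
\newcommand{\RR}{\mathcal R}
\newcommand{\bs}{\boldsymbol}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ka}{\kappa}
\newcommand{\te}{\theta}
\newcommand{\de}{\delta}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\ula}{{\underline\lambda}}
\newcommand{\umu}{{\underline\mu}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\ti}{\widetilde}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title{Uniqueness of two-bubble wave maps in every equivariance class}
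\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider $k$-equivariant wave maps from $\R^{1+2}$ to $\mathbb S^2$ that are topologically trivial and have twice the energy of the harmonic map. Jendrej and Lawrie proved that for $k\ge4$ there is, up to symmetries, exactly one such map that does not scatter. We prove this for the remaining classes $k=1,2,3$, with the exact rate of concentration. The threshold dynamics are thus classified for all $k$.

For $k=1$ the solution blows up in finite time, and its uniqueness is a case of a more general theorem. That theorem also gives the Radiative Uniqueness Conjecture of Jendrej, Lawrie and Rodriguez for radiation fields satisfying natural derivative bounds at the origin.
\end{abstract}
\maketitle

\section{Introduction}

We study wave maps $\R^{1+2}\to\mathbb S^2\subset\R^3$ of the form $(\sin u\cos k\vartheta,\sin u\sin k\vartheta,\cos u)$, where $(r,\vartheta)$ are polar coordinates, $u=u(t,r)$, and $k\ge1$ is an integer. The angle $u$ solves
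\begin{equation}\label{wm}
\p_t^2u-\Delta u+r^{-2}f(u)=0,\qquad f(u):=\tfrac{k^2}2\sin2u,\qquad \Delta:=\p_r^2+r^{-1}\p_r .
\end{equation}
We write $\bs u=(u,\p_tu)$, and $\bs w=(w,\dot w)$ for a general pair. The energy
\[
\E(\bs u)=\pi\int_0^\infty\Big((\p_tu)^2+(\p_ru)^2+k^2\frac{\sin^2u}{r^2}\Big)r\,dr
\]
is conserved, and the scaling $u\mapsto u(t/\mu,r/\mu)$ preserves both it and the equation. Topologically trivial data belong to $\HH=H\times L^2$, where $L^2=L^2(r\,dr)$ and $\|w\|_H^2=\|\p_rw\|_{L^2}^2+k^2\|w/r\|_{L^2}^2$. The harmonic map $Q(r)=2\arctan r^k$ has energy $\E(\bs Q)=4\pi k$. We set $Q_\la(r)=Q(r/\la)$ and $\bs Q_\la=(Q_\la,0)$.

\subsection{Threshold dynamics and bubbling}
Solutions of \eqref{wm} can blow up by concentrating a harmonic map \cite{KST,RS,RR}. In $\HH$, however, all solutions with $\E<2\E(\bs Q)$ scatter \cite{CKLS}. A solution on $(T_-,T_+)$ with $\E=2\E(\bs Q)$ is called a \emph{two-bubble in forward time} if, for some sign and some continuous $\la(t),\mu(t)>0$,
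\[
\|\bs u(t)\mp(\bs Q_{\la(t)}-\bs Q_{\mu(t)})\|_\HH+\la(t)/\mu(t)\to0\quad\text{as }t\to T_+ .
\]
We rely on the following result, due to Jendrej and Lawrie for $k\ge2$ and to Rodriguez for $k=1$.

\begin{thm}[{\cite[Theorem 1.6]{JL1}, \cite[Theorem 1.7]{R}}]\label{t:old}
A maximal solution $\bs u(t)\in\HH$ with $\E(\bs u)=2\E(\bs Q)$ scatters in at least one time direction. If it does not scatter forward in time, it is a two-bubble in forward time, with $\la(t)\to0$ and $\mu(t)\to\mu_0\in(0,\infty)$. In that case $T_+=\infty$ if $k\ge2$. If $k=1$, then $T_+<\infty$ and $\la(t)\simeq(T_+-t)^2/|\log(T_+-t)|$.
\end{thm}

Two-bubbles were constructed by Jendrej \cite{J} for $k\ge3$ and by Rodriguez \cite{R} for $k=1$. It is remarked in \cite{JL1} that the method of \cite{J} should also apply to $k=2$. Jendrej and Lawrie \cite{JL3} proved uniqueness for $k\ge4$, using the refined construction in \cite{JL2}, and stated that they expect it for $k=1,2,3$ as well. Soliton resolution has since been established \cite{DKMM,JL4}, and further bubble trees have been constructed \cite{JK,KP,HK}. To our knowledge, uniqueness has remained open for $k\le3$.

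\subsection{Main results: uniqueness for all $k$}
Set $\rho_k=(\frac{8k}\pi\sin\frac\pi k)^{1/2}$ for $k\ge2$.

\begin{thm}[Uniqueness of two-bubbles]\label{t:main}
Let $k\ge1$. There is a solution $\bs u_c:(-\infty,T_+)\to\HH$ of \eqref{wm}, with $T_+=0$ if $k=1$ and $T_+=\infty$ if $k\ge2$, such that
\[
\lim_{t\to T_+}\|\bs u_c(t)-(\bs Q_{\la_c(t)}-\bs Q)\|_\HH=0,\qquad
\la_c(t)=\begin{cases}t^2/|\log|t||&k=1,\\ e^{-\rho_2t}&k=2,\\ (\frac{k-2}2\rho_kt)^{-\frac2{k-2}}&k\ge3.\end{cases}
\]
Every two-bubble in forward time equals $\pm u_c\big(\frac{t-t_0}{\mu_0},\frac r{\mu_0}\big)$ for some sign, $t_0\in\R$ and $\mu_0>0$.
\end{thm}

The case $k\ge4$ is the theorem of \cite{JL3}, which we quote. We prove the cases $k=1,2,3$. Together with Theorem~\ref{t:old}, this gives the full classification.

\begin{thm}[Classification at the threshold]\label{t:class}
Let $k\ge1$ and let $\bs u(t)\in\HH$ solve \eqref{wm} with $\E(\bs u)=2\E(\bs Q)$. Then either $\bs u$ scatters in both time directions, or it equals $\bs u_c$ up to sign, scaling, time translation and time reversal.
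\end{thm}

For $k=1$, the solution $\bs u_c$ concentrates one bubble and leaves behind the radiation $-Q$. We prove uniqueness for a much larger class of radiation fields. As in \cite{JLR}, we place the blow-up at $t=0^+$.

\begin{thm}[Radiative uniqueness]\label{t:rad}
Let $k=1$, $\nu\ge1$ and $\sigma\in(0,1]$. Let $\bs u^*$ be a finite energy solution of \eqref{wm} on $[0,t_0]$ such that $|u^*(t,r)|\ls r$. Suppose that for a continuous function $a$ with $|a(t)|\ls t^{\nu-1}$,
\begin{equation}\label{rad}
|u^*(t,r)+2a(t)r|\ls t^{\nu-1-\sigma}r^{1+\sigma}\quad(r\le t),\qquad\|\bs u^*(t)\|_{\HH(r\le t)}\ls t^\nu .
\end{equation}
Then there is at most one solution $\bs u$, defined for small $t>0$, such that
\begin{equation}\label{bub}
\lim_{t\to0^+}\|\bs u(t)-\bs Q_{\la(t)}-\bs u^*(t)\|_\HH=0\quad\text{for some continuous }\la(t)\simeq t^{\nu+1}/|\log t|.
\end{equation}
\end{thm}

Let $\nu>\frac92$ and $q<0$, and let $\bs u^*_0\in\HH$ have the form $(qr^\nu+o(r^\nu),0)$ or $(0,qr^{\nu-1}+o(r^{\nu-1}))$ as $r\to0$. By \cite[Theorem 1.1]{JLR}, there is a solution with
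\begin{equation}\label{jlr}
\bs u(t)=\bs Q_{\la(t)}+\bs u^*_0+o_\HH(1),\qquad\la(t)=o(t)\qquad\text{as }t\to0^+,
\end{equation}
and every such solution has $\la(t)\simeq t^{\nu+1}/|\log t|$. The Radiative Uniqueness Conjecture \cite[Conjecture 1.9]{JLR} asserts that there is only one.

\begin{cor}\label{c:rad}
Suppose in addition that $\sum_{j\le3}|(r\p_r)^ju_0^*|+r\sum_{j\le2}|(r\p_r)^j\dot u_0^*|\ls r^\nu$ near $r=0$. Then exactly one solution satisfies \eqref{jlr}.
\end{cor}

\begin{rem}
The derivative bounds hold for the model fields, which equal $(qr^\nu,0)$ or $(0,qr^{\nu-1})$ near the origin. We do not treat remainders $o(r^\nu)$ with no control on their derivatives.
\end{rem}

\begin{rem}
For $k\ge4$, \cite{JL2} shows that $\bs u_c$ is smoother than a general finite energy solution. We neither use nor prove such regularity for $k\le3$.
\end{rem}

\subsection{An outline of the proof}
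In \cite{JL3} an arbitrary two-bubble is modulated around a reference solution, which must have one derivative more than the energy. We instead subtract two arbitrary solutions at the same time. Write them as $Q_{\la_i}-Q_{\mu_i}+g_i$. The equation for $g_2-g_1$ contains $g_2$ multiplied by the difference of the potentials at scales $\la_1$ and $\la_2$. This term is too large for energy estimates, but it is exactly critical for local energy decay.

The zero mode $r\p_rQ$ obstructs local energy decay, and for $k=1$ it is not in $L^2$. We remove it with a Volterra operator $T$ of order zero. The conjugated potential turns out to be repulsive for every $k$, so a Morawetz estimate holds at the energy level even when $\la$ depends on time. We then show that $Tg_i$ is smaller than its natural size, which makes the critical term perturbative.

The operator $T$ comes from the classical double commutation method \cite{D,GT}. Repulsivity after a Darboux transformation was used for wave maps in \cite{RS,RR} and for solitons on the line in \cite{KMM}; see \cite{PP} for a case with a resonance. The multiplier $r/(r+A)$ is standard \cite{MS}. The modulation framework is that of \cite{J,JL1,R,JLR}. Our final step, a contraction in a weighted norm after classifying the dynamics, is close in spirit to \cite{JKL}.

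\section{Preliminaries}

From now on $k\in\{1,2,3\}$. We use the notation
\[
\ang{v\mid w}=\int_0^\infty vw\,r\,dr,\quad w_\la=w(\cdot/\la),\quad w_\ula=\la^{-1}w_\la,\quad\La=r\p_r,\quad\La_0=1+\La,
\]
and the pointwise densities $|w|_1=|\p_rw|+|w|/r$ and $|\bs w|=|w|_1+|\dot w|$. Recall that $\|w\|_{L^\infty}\ls\|w\|_H$. By the Cauchy theory (see \cite[Section 2]{JL1}), solutions satisfy $r^{-2/3}u\in L^3_tL^6$ on compact time intervals, and they continue as long as this norm is finite. Put
\[
y=\La Q=k\sin Q,\qquad V_\la=-2r^{-2}y_\la^2,\qquad\LL_\la=-\Delta+k^2r^{-2}+V_\la,\qquad\LL=\LL_1 .
\]
The operator $\LL$ is nonnegative, its kernel in $H$ is spanned by $y$, and $V_1$ is a compact perturbation of the form $\|\cdot\|_H^2$. Hence, for any $Z\in H^*$ with $\ang{Z\mid y}\ne0$,
\begin{equation}\label{coer}
\|w\|_H^2\ls\ang{\LL w\mid w}+\ang{w\mid Z}^2 .
\end{equation}

\subsection{Removing the zero mode}
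Define
\[
N(r)=\int_0^ry^2s\,ds,\qquad z=\frac yN,\qquad Kw=z\int_0^rwy\,s\,ds,\qquad T=\mathrm{Id}-K.
\]
Then $Ty=0$ and $z\simeq r^{-k-2}$ for $r\le1$. If $k\ge2$, then $N_\infty:=N(\infty)=2\pi/\sin(\pi/k)=16k/\rho_k^2$. If $k=1$, then $N=4\log r+O(1)$ at infinity, and terms containing $N_\infty^{-1}$ are read as zero. Note that $\int_r^\infty z^2s\,ds=N(r)^{-1}-N_\infty^{-1}$.

\begin{lem}\label{l:T}
On $L^2$ we have $T^*Tw=w-N_\infty^{-1}\ang{w\mid y}y$. Moreover,
\[
T\LL=\ti\LL T,\qquad\ti\LL:=-\Delta+r^{-2}\Omega,\qquad\Omega:=k^2\cos2Q-2r^2(\log N)'',
\]
and
\begin{equation}\label{rep}
\Omega\ge k^2,\qquad2\Omega-\La\Omega\ge2 .
\end{equation}
The function $\Omega$ is bounded, and $|\Omega-(k+2)^2|+|\La\Omega|\ls r^2$ for $r\le1$. For $r\ge1$ we have $|\La\Omega|\ls rz/N$, and $\Omega-k^2\ls r^{2-2k}$.
\end{lem}

\begin{proof}
With $J=\int_0^rwy\,s\,ds$ we have $r(Tw)^2=rw^2-(J^2/N)'$. Integrating gives the first identity.

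For $w\in C_c^\infty(0,\infty)$, use $\int_0^ry(\LL w)s\,ds=r(wy'-w'y)$, $ryz=(\log N)'$ and $\LL z=2(\log N)''z$. These give
\[
T\LL w-\LL Tw=(\LL z)J-2(\log N)''w=-2(\log N)''Tw .
\]

To prove \eqref{rep}, set $c=k\cos Q$, $n=\La N/N$ and $p=n-c-1$. Then $\La y=cy$, $\La c=-y^2=c^2-k^2$ and $\La n=n(2+2c-n)$. Direct computation gives
\[
\varsigma:=-\La p=p^2-(1+c)^2-y^2,\qquad\La\varsigma=-2p\varsigma+2y^2,\qquad\Omega=(p+1)^2+\varsigma .
\]
The function $\varphi=N/(ry)$ vanishes at $0$ and satisfies $\La\varphi=p\varphi$. Thus $\La(\varphi^2\varsigma)=2\varphi^2y^2>0$, and so $\varsigma>0$. This means $p^2>(1+c)^2+y^2\ge(k-1)^2$. Since $p(0)=k+1$, we get $p>k-1$ and $\Omega\ge k^2$. Also
\[
2\Omega-\La\Omega=2(p+1)^2+4(p+1)\varsigma-2y^2\ge2(p+1)^2-2p^2\ge2 .
\]
The asymptotics follow from $\Omega=k^2\cos2Q+2n(n-1-2c)$. Indeed $n$ is analytic in $r^{2k}$ near $0$, with $n(0)=2k+2$, and $n\simeq r^{2-2k}/N$ for $r\ge1$.
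\end{proof}

Fix a smooth nonincreasing $\zeta$ with $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$. Define
\[
Z=-y\int_r^\infty\frac{\zeta'}N\,ds,\qquad\phi=(1-\zeta)z,\qquad Sw=w+y\int_0^\infty(\mathbf 1_{s<r}-\zeta(s))\,wz\,s\,ds .
\]
Then $Z$ is supported in $[0,2]$, is a multiple of $y$ near $0$, and satisfies $\ang{Z\mid y}=1$ and $TZ=-\phi$. With $J$ as above, $w=Tw+yJ/N$, $(J/N)'=rzTw$ and $\ang{w\mid Z}=-\int\zeta'J/N\,ds$. Therefore
\begin{equation}\label{inv}
w=STw+\ang{w\mid Z}y .
\end{equation}
We denote by $T_\la,K_\la,S_\la,\ti\LL_\la$ the operators at scale $\la$; for example $K_\la w=z_\ula\int_0^rwy_\ula s\,ds$. A superscript $(j)$ denotes $(\la\p_\la)^j$, and $T'=T^{(1)}$.

\begin{lem}\label{l:map}
The following hold uniformly in $\la$, for $0\le j\le2$.

\textup{(a)} $T^{(j)}_\la$ is bounded on $L^2$. If $B$ is $K^{(j)}_\la$ or $(S_\la-\mathrm{Id})^{(j)}$ and $\gamma\in\{0,\frac12\}$, then $\|r^{-\gamma}|Bw|_1\|_{L^2}\ls\|r^{-\gamma-1}w\|_{L^2}$.

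\textup{(b)} For $j=1,2$ and $r\ge1$ we have $|T^{(j)}\bs w|\ls z\|\bs w\|_\HH$. If $k=1$, then for $r\ge1$
\[
|T'\bs w|\ls z|\ang{\dot w\mid\La_0y}|+zN^{-1/2}\|\bs w\|_\HH .
\]

\textup{(c)} Let $k\ge2$, $\mu\simeq1$ and $\la\ll1$. Then
\begin{gather*}
\|K_\la(V_\mu w)\|_{L^2}+\|V_\mu K_\la w\|_{L^2}+|\ang{K_\la w\mid Z_\umu}|\ls\la^{k-1}\|w\|_H,\\
\|K_\la y_\umu\|_H+\|r^{-1}(\Omega_\la-k^2)y_\umu\|_{L^2}\ls\la^{k-1}.
\end{gather*}
The bounds involving $K_\la$ persist when $\la\p_\la$ or $\p_\mu$ is applied.
\end{lem}

\begin{proof}
For (a) and (b) take $\la=1$. We have $T'w=\La_0z\int_0^rwy\,s\,ds+z\int_0^rw\La_0y\,s\,ds$, and a similar formula for $T^{(2)}$. For $i\ge1$ we have $|\La_0^iy|\ls y$, $|\La_0^iz|\ls z$ and $\La_0^iy\in L^2$. For $r\ge1$ we also have $|\La_0^iz|\ls z/N$, and $|\La_0y|\ls r^{-3}$ if $k=1$. Part (b) follows from these bounds and from
\[
\int_0^r|\dot w|y\,s\,ds\le N^{1/2}\|\dot w\|_{L^2},\qquad\int_0^r|w|y\,s\,ds\ls r\|w\|_H .
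\]
For $j=1,2$, the $L^2$ bound follows from (b) on $r\ge1$ and from Hardy's inequality on $r\le1$. Since $ry$ and $r^2yz$ are bounded, and $rz$ is bounded on $r\ge1$, we have
\[
|Bw|_1\ls\frac{|w|}r+\frac1{r^2}\int_0^\infty\min\Big(1,\frac{r^2}{s^2}\Big)|w(s)|\,ds .
\]
Young's inequality for the measure $ds/s$ completes (a).

For (c), direct integration gives $|K_\la w|\ls(\la/r)^{k-1}\|w\|_H$ and
\[
r|K_\la y_\umu|_1+(\Omega_\la-k^2)y_\umu\ls\la^k\min(r/\la,1,r^{-2}).
\]
Also $|V_\mu w|\ls y_\mu\|w\|_H$, and $K_\la$ has a positive kernel. This proves (c). The differentiated kernels obey the same bounds.
\end{proof}

\subsection{Local energy decay}
We work on time intervals $I$, called \emph{windows}, on which the inner scale satisfies $\la\simeq\ell\ll1$. There are two settings, with the following parameters.
\[
\begin{array}{l|c|c|c|c|c|c}
&I&\ell&L&\eps&\te&\ka\\\hline
\text{Case A }(k=2,3)&|I|\le\tau:=1&\text{a value of }\la\text{ on }I&1&\ell^{k/2}&\ell^{k/2-1}&\ell^{1/4}\\
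\text{Case B }(k=1)&I\subset[\tau,2\tau]&\tau^{\nu+1}/L&|\log\tau|&\tau^\nu L^{-1/2}&1&L^{-1/2}
\end{array}
\]
Here $\eps$ is the natural size of the error, $\te$ is the relative change of $\la$ across a window, and $\ka$ is a small gain. In both cases
\[
\tau\eps/\ell=\te L^{1/2},\qquad\eta:=(\ell/\tau)^{3/8}\ls\ka/L^2 .
\]
In Case A there is an outer scale $\mu(t)\in[\frac12,2]$. \emph{In Case B all terms containing $\mu$, and the functions $b$ and $\xi$ below, are absent.}

Time norms are taken over $I$. Define
\[
\|\bs w\|_X=\|\bs w\|_{L^\infty\HH}+\|r^{-3/2}w\|_{L^2L^2}+\sup_{A>0}A^{-1/2}\big\||\bs w|\big\|_{L^2L^2(r\le A)},\qquad\|w\|_X=\|(w,0)\|_X .
\]
Let $Y$ be the sum of $L^1L^2$ and the space with norm $\sum_{A\in2^{\mathbb Z}}A^{1/2}\|\cdot\|_{L^2L^2(A\le r\le2A)}$, and put $\|\bs F\|_Y=\||\bs F|\|_Y$. Then $\iint|\bs F||\bs w|\,r\,dr\,dt\ls\|\bs F\|_Y\|\bs w\|_X$. By Lemma~\ref{l:map}(a), $T^{(j)}_{\la(t)}$ and $S^{(j)}_{\la(t)}$ are bounded on first components in $X$.

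Let $R=\ell^{3/4}\tau^{1/4}=\eta^2\tau$. Splitting at $r=R$ gives
\begin{equation}\label{split}
\|F\|_Y\ls\eta\tau^{1/2}\|F\|_{L^2L^2}+\|F\|_{L^1L^2(r\ge R)} .
\end{equation}
We say that $\psi$, which may depend on $t$, has \emph{type $z$} if $\|\psi\|_{L^2}\ls1$ and $|\psi|\ls z$ for $r\ge1$. Then $\|\psi_\ula\|_{L^2(r\ge R)}\ls\ka$. Hence, for any function $m(t)$,
\begin{equation}\label{type}
\|m\psi_\ula\|_Y\ls\ka\tau^{1/2}\|m\|_{L^2},\qquad\|\ang{\dot w\mid\psi_\ula}\|_{L^2}\ls\tau^{1/2}\big(\eta\|\bs w\|_X+\ka\|\bs w\|_{L^\infty\HH}\big).
\end{equation}
If $\psi$ has \emph{type $z/N$}, defined in the same way, then $\ka$ improves to $\ka/L$ in \eqref{type}.

\begin{lem}\label{l:lin}
Let $\bs w\in C(I;\HH)$ solve
\begin{equation}\label{lin}
\p_tw=\dot w+\xi(t)y_\umu+G,\qquad\p_t\dot w=-(\ti\LL_\la+V_\mu)w+F,
\end{equation}
where $\bs F=(G,F)\in L^1\HH$ and $\xi\in L^1$. Put $\JJ(\bs w)=\|\dot w\|_{L^2}^2+\ang{(\ti\LL_\la+V_\mu)w\mid w}$. Then
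\begin{align}
\|\bs w\|_X&\ls\|\bs w\|_{L^\infty\HH}+\|\xi\|_{L^1}+\|\bs F\|_Y,\label{mor}\\
\|\bs w(t)\|_\HH^2&\ls\JJ(\bs w(t))+\ang{w(t)\mid Z_\umu}^2 .\label{Jc}
\end{align}
If also $\|\la'\|_{L^2}\ls\tau^{1/2}\eps$ and $|\mu'|\ls\eps$, then
\begin{equation}\label{en}
\osc_I\JJ(\bs w)\ls\|\bs w\|_X\big(\|\bs F\|_Y+\ka\te\|\bs w\|_{L^\infty\HH}+\ka\te\|\xi\|_{L^1}\big).
\end{equation}
\end{lem}

\begin{proof}
We have $\ti\LL_\la=-\Delta+(k+2)^2r^{-2}+O(\la^{-1}r^{-1})$. So $\bs w$ solves a free equivariant wave equation with forcing in $L^1\HH$, and the identities below are justified by smooth approximation.

For \eqref{mor}, move $\xi y_\umu$ and $V_\mu w$ into the forcing. Let $\psi=r^{1/2}w$, $\dot\psi=r^{1/2}\dot w$ and $U=r^{-2}(\Omega_\la-\frac14)$. By \eqref{rep}, $-\p_rU\ge\frac32r^{-3}$. Let $\chi=r/(r+A)$. Then $0\le\chi'\le\chi/r$ and $0\le\chi'''\le\frac89\chi/r^3$. Up to terms bounded by $\int|\bs F||\bs w|r\,dr$,
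\begin{align*}
-\frac d{dt}\int\dot\psi\big(\chi\psi_r+\tfrac12\chi'\psi\big)dr&=\int\chi'\psi_r^2-\big(\tfrac12\chi U_r+\tfrac14\chi'''\big)\psi^2\,dr\ge\int\chi'\psi_r^2+\frac{\chi\psi^2}{2r^3}\,dr,\\
\frac d{dt}\int\chi'\psi\dot\psi\,dr&=\int\chi'(\dot\psi^2-\psi_r^2-U\psi^2)+\tfrac12\chi'''\psi^2\,dr .
\end{align*}
Both differentiated quantities are $O(\|\bs w\|_\HH^2)$, uniformly in $A$. Integrate in time, take the supremum over $A$, and also let $A\to0$. This gives
\[
\|\bs w\|_X^2\ls\|\bs w\|_{L^\infty\HH}^2+\iint|\bs F||\bs w|\,r\,dr\,dt<\infty,
\]
and \eqref{mor} follows.

The bound \eqref{Jc} follows from $\Omega\ge k^2$ and \eqref{coer}. For \eqref{en}, use $\LL_\mu y_\mu=0$ to obtain
\[
\tfrac12\JJ'=O\Big(\int|\bs F||\bs w|r\,dr\Big)+\xi\ang{r^{-2}(\Omega_\la-k^2)y_\umu\mid w}-\frac{\la'}{2\la}\ang{r^{-2}(\La\Omega)_\la w\mid w}+O(|\mu'|\|w\|_H^2).
\]
In Case A the second and fourth terms are acceptable, by Lemma~\ref{l:map}(c) and $\ell^{k-1}+\eps\ls\ka\te$. In the third term, $r^{-1}(\La\Omega)_\la w$ is $\|w\|_H$ times a rescaled function of type $z/N$. By \eqref{type}, its contribution is $\ls\ka L^{-1}(\tau\eps/\ell)\|w\|_{L^\infty H}\|\bs w\|_X$, which is acceptable.
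\end{proof}

\section{Modulation analysis}

\subsection{The transformed system}
In Case A, let $\bs u$ have energy $2\E(\bs Q)$ and be close to some $\bs Q_\la-\bs Q_\mu$ with $\la\ll\mu\simeq1$. Put $u^\flat=-Q_\mu$, $\dot g=\p_tu$ and $a=\mu^{-k}$. In Case B, let $\bs u$ satisfy \eqref{bub}, and put $u^\flat=u^*$ and $\dot g=\p_t(u-u^*)$. In both cases, the implicit function theorem gives $C^1$ parameters such that
\begin{equation}\label{dec}
u=Q_\la+u^\flat+g,\qquad\ang{g\mid Z_\ula}=\ang{g\mid Z_\umu}=0 .
\end{equation}
If one starts from any decomposition with a small error, this changes the parameters by a relative amount bounded by that error.

\begin{lem}\label{l:apriori}
In Case A, $\|\bs g\|_\HH\ls\la^{k/2}$. In Case B, $\|\bs g(t)\|_\HH\ls t^\nu$.
\end{lem}

\begin{proof}
In Case A, \cite[Lemma 3.1]{JL1} provides a decomposition with error $O((\la/\mu)^{k/2})$. By the preceding sentence, the bound also holds for \eqref{dec}.

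In Case B, \eqref{bub} gives $\E(\bs u)=\E(\bs Q)+\E(\bs u^*)$. Also $\bs u(t)-(\pi,0)-\bs u^*(t)\to0$ in $\HH(r\ge r_0)$ for every $r_0>0$. By finite speed of propagation, $u=\pi+u^*$ for $r\ge t$. So the energy of $\bs u(t)$ in $r\le t$ is $\E(\bs Q)+O(t^{2\nu})$.

Replace $\bs u(t)$ on $r>t$ by $(\pi+u^*(t,t)t/r,0)$, and call the result $\bs Q_\la+\ti{\bs g}$. Its energy is $\E(\bs Q)+O(t^{2\nu})$, and $\|\ti{\bs g}-\bs g\|_\HH\ls t^\nu$ by \eqref{rad}. Expanding the energy around $\bs Q_\la$ and using \eqref{coer} and \eqref{dec}, we get $\|\ti{\bs g}\|_\HH\ls t^\nu$.
\end{proof}

Set $\Phi=Q_\la+u^\flat$ and $\Xi=4r^{k-2}y^2$, so that $\ang{\Xi\mid y}=8k^2$. Then
\begin{equation}\label{geq}
\p_tg=\dot g+\la'y_\ula-\mu'y_\umu,\qquad\p_t\dot g=-\LL_\la g-V^\flat g-a\la^{k-1}\Xi_\ula-\RR .
\end{equation}
Here $V^\flat=-2k^2r^{-2}\sin^2u^\flat$, which equals $V_\mu$ in Case A, and $\RR=\RR_0+\RR_1g+\RR_2$ with
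\begin{align*}
\RR_0&=-r^{-2}\big(y_\la^2(\sin2u^\flat+4ar^k)+k^2\sin^2u^\flat\sin2Q_\la\big),\\
\RR_1&=k^2r^{-2}\big(4\sin^2Q_\la\sin^2u^\flat-\sin2Q_\la\sin2u^\flat\big),\\
\RR_2&=k^2r^{-2}\big({-}\sin2\Phi\sin^2g+\tfrac12\cos2\Phi\,(\sin2g-2g)\big).
\end{align*}
Our unknowns are
\[
\bs v=(T_\la g,T_\la\dot g),\qquad b=-N_\infty^{-1}\ang{\dot g\mid y_\ula}.
\]
By \eqref{inv} and Lemma~\ref{l:T},
\begin{equation}\label{rec}
g=S_\la v,\qquad\dot g=-by_\ula+T_\la^*\dot v,\qquad\|\dot g\|_{L^2}^2=N_\infty b^2+\|\dot v\|_{L^2}^2 .
\end{equation}
Differentiating the orthogonality conditions gives
\begin{equation}\label{mod}
\begin{aligned}
(1-\gamma_1)\la'&=b+\ang{\dot v\mid\phi_\ula}+\mu'\ang{y_\umu\mid Z_\ula},&\gamma_1&=\la^{-1}\ang{g\mid(\La_0Z)_\ula},\\
(1+\gamma_2)\mu'&=\ang{\dot v\mid T_\la Z_\umu}+(\la'-b)\ang{y_\ula\mid Z_\umu},&\gamma_2&=\mu^{-1}\ang{g\mid(\La_0Z)_\umu}.
\end{aligned}
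\end{equation}
The second line is absent in Case B. We have $|\gamma_i|\ls\|g\|_H$, and the two pairings between different scales are $O(\la^{k-1})$. Hence
\begin{equation}\label{mod2}
|\la'-b|+|\mu'|\ls\|\bs v\|_\HH .
\end{equation}
In Case A it follows that $|\la'|\ls\la^{k/2}$, so every interval of length at most $1$ is a window. In both cases $\|\bs g\|_\HH+|\la'|\ls L^{1/2}\eps$ on each window.

Now apply $T_\la$ to \eqref{geq}. This is legitimate in the sense of distributions, since $T_\la^*$ maps $C_c^\infty(0,\infty)$ into $H$. We find that $\bs v$ solves \eqref{lin} with $\xi=-\mu'$ and $\bs F=(0,F^0)+\bs F^1+\bs F^2$, where
\[
F^0=-a\la^{k-1}(T\Xi)_\ula,\qquad\bs F^1=\frac{\la'}\la T'_\la\bs g,\qquad\bs F^2=\big(\mu'K_\la y_\umu,\ V_\mu v-T_\la(V^\flat g+\RR)\big).
\]
For $r\ge1$ we have $T\Xi=-8k^2z+O(r^{-k-2})$, and this expansion can be differentiated.

\begin{lem}\label{l:src}
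On each window, $\|\bs v\|_X\ls L\eps$, and
\begin{gather}
\|F^0\|_Y\ls\ka\te L^{1/2}\eps,\qquad\|\bs F^1\|_Y\ls\ka\tau^{1/2}\ell^{-1}\|\la'\|_{L^2}\|\bs g\|_{L^\infty\HH},\label{F01}\\
\|\bs F^2\|_{L^1\HH}+\|\RR\|_{L^1L^2}\ls\ka^2\te(\te\eps+\|\bs v\|_X).\label{F2}
\end{gather}
\end{lem}

\begin{proof}
The bounds \eqref{F01} follow from \eqref{type} and Lemma~\ref{l:map}(b).

\emph{Linear terms of $\bs F^2$.} In Case A, $V_\mu v-T_\la(V_\mu g)=K_\la(V_\mu g)-V_\mu K_\la g$, and Lemma~\ref{l:map}(c) applies to this term and to $\mu'K_\la y_\umu$. In Case B, $|rV^\flat|\ls1$. In both cases $|r\RR_1|\ls\ell^{k-1}$, because $|\sin u^\flat|\ls\min(r^k,1)$. These terms contribute $\tau\ell^{k-1}\|\bs v\|_X$.

\emph{The term $\RR_0$.} In Case A, $|\sin2u^\flat+4ar^k|\ls\min(r^{3k},r^k)$, and so $\|\RR_0\|_{L^2}\ls\ell^k$. In Case B, $|\sin2u^*+4ar|$ is $O(t^{\nu-1-\sigma}r^{1+\sigma})$ for $r\le t$ and $O(r)$ for $r\ge t$. Hence
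\[
\|\RR_0\|_{L^2}\ls\tau^{\nu-1}(\ell/\tau)^\sigma+(\ell/\tau)^2+\ell L^{1/2}.
\]
In both cases $\|\RR_0\|_{L^1L^2}\ls\ka^2\te^2\eps$.

\emph{The term $\RR_2$.} We have $|\sin2\Phi|\ls y_\la+\min(r,1)\ls(r/\ell)^{1/2}$, and
\begin{equation}\label{nl}
\begin{gathered}
\|r^{-2}(r/\ell)^{1/2}g_1g_2\|_{L^1L^2}\ls(\tau/\ell)^{1/2}\|g_1\|_{L^\infty H}\|g_2\|_X,\\
\|r^{-2/3}g\|_{L^3L^6}^3\ls\|g\|_{L^\infty H}\|r^{-3/2}g\|_{L^2L^2}^2 .
\end{gathered}
\end{equation}
The first bound is H\"older's inequality. The second follows from $\sup_r(r^{-1/2}g^2)\ls\|g\|_H\|r^{-3/2}g\|_{L^2}$.

Since $\tau\ell^{k-1}+(\tau/\ell)^{1/2}L^{1/2}\eps\ls\ka^2\te$, we obtain \eqref{F2} up to the extra term $L^{1/2}\eps\|r^{-3/2}v\|_{L^2L^2}^2$. The Cauchy theory gives $\bs F\in L^1\HH$, so $\|\bs v\|_X$ is finite, and \eqref{mor} yields
\[
\|\bs v\|_X\ls L\eps+L^{1/2}\eps\|r^{-3/2}v\|_{L^2L^2}^2
\]
on every subinterval of $I$. A continuity argument gives $\|\bs v\|_X\ls L\eps$, and the extra term is then absorbed in \eqref{F2}.
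\end{proof}

\subsection{The classes $k=2,3$}
We first derive two identities for $b$. Differentiate its definition and use $\LL y=0$ and $\ang{y\mid\La_0y}=0$:
\[
N_\infty b'=8k^2a\la^{k-1}+\ang{V_\mu g+\RR\mid y_\ula}+\frac{\la'}\la\ang{\dot v\mid(T\La_0y)_\ula}.
\]
Here $|\ang{V_\mu g\mid y_\ula}|\ls\ell^{k-1}\eps$, and $T\La_0y$ has type $z$. By Lemma~\ref{l:src} and \eqref{type},
\begin{equation}\label{b'}
\big\|b'-\tfrac k2\rho_k^2a\la^{k-1}\big\|_{L^1(I)}\ls\ka\te\eps=\ka\ell^{k-1}.
\end{equation}

Next, $-\Delta\Phi+r^{-2}f(\Phi)=a\la^{k-1}\Xi_\ula+\RR_0=:\mathcal F_0$, and $\|r\mathcal F_0\|_{L^2}\ls\la^k$. Since $\p_\la\E(\Phi,0)=-2\pi\ang{\mathcal F_0\mid y_\ula}$, we get
\[
\E(\Phi,0)=2\E(\bs Q)-16\pi k(\la/\mu)^k+e(\la/\mu),\qquad e(0)=0,\quad|e'(x)|\ls x^k .
\]
The identity $\E(\bs u)=2\E(\bs Q)$ and \eqref{rec} then give
\begin{equation}\label{b2}
b^2=\rho_k^2(\la/\mu)^k-N_\infty^{-1}\big(\|\dot v\|_{L^2}^2+\pi^{-1}e(\la/\mu)+2\ang{\mathcal F_0\mid g}+\mathcal Q\big),
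\end{equation}
where
\[
\mathcal Q=\int_0^\infty\Big((\p_rg)^2+\frac{k^2}{r^2}\big(\sin^2(\Phi+g)-\sin^2\Phi-g\sin2\Phi\big)\Big)r\,dr=O(\|g\|_H^2).
\]

\begin{prop}\label{p:A}
Let $k\in\{2,3\}$, and let $\bs u$ be a two-bubble in forward time with sign $+$ and $\mu(t)\to1$. On all sufficiently late windows,
\[
\|\bs v\|_X\ls\ka^{1/2}\te\eps,\qquad|\mu-1|\ls\ell,\qquad|b+\rho_k\la^{k/2}|+|\la'+\rho_k\la^{k/2}|\ls\ka^{1/2}\eps .
\]
\end{prop}

\begin{proof}
Let $I_n=[n,n+1]$. A subscript $n$ marks the parameters of $I_n$.

\emph{Step 1: summability.} Since $b\to0$, \eqref{b'} gives $-b(n)\simeq\Sigma(n)$, where $\Sigma(t)=\int_t^\infty\la^{k-1}$. As $|b|\ls\la^{k/2}$, we get $\Sigma\ls\la^{k/2}$. The reverse bound follows from $|(\la^{k/2})'|\ls\la^{k-1}$. Thus, for every $\alpha>0$,
\begin{equation}\label{sum}
\sum_{j\ge n}\te_j\eps_j^\alpha\simeq\int_n^\infty(-\Sigma')\Sigma^{\alpha-1}\,dt\ls\eps_n^\alpha .
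\end{equation}
Since $|\mu'|\ls\eps=\te\ell$, it follows that $|\mu-1|\ls\ell$.

\emph{Step 2: a corrector.} If $k=2$, put $P=0$. If $k=3$, then $rT\Xi$ and $rT'y$ lie in $L^2$. Since $\Omega\ge k^2$, there are $P_0,P_1\in H$ with $\ti\LL P_0=-T\Xi$ and $\ti\LL P_1=-T'y$. These equations show that $\p_r\La P_i=r\Delta P_i\in L^2$, so $\La P_i\in H$. Put $P=a\la^3(P_0)_\la+b^2(P_1)_\la$. By \eqref{b'},
\[
\|P\|_{L^\infty H}+\|\p_tP\|_{L^1H}+\|V_\mu P\|_{L^1L^2}\ls\ell^3=\ka^2\te^2\eps .
\]
By \eqref{rec}, the second component $F^1$ of $\bs F^1$ satisfies
\[
F^0+F^1-\ti\LL_\la P=\frac{\la'}\la T'_\la T_\la^*\dot v-\frac{b(\la'-b)}\la T'_\la y_\ula .
\]
By \eqref{type} and \eqref{mod2}, this is $O(\ka\te\|\bs v\|_X)$ in $Y$. The same holds for the first component of $\bs F^1$.

\emph{Step 3: iteration.} Suppose that $\|\bs v\|_X\ls m$ on all late windows, where $m=\ka^{i/2}\eps$ and $m\ge\te\eps$. This holds for $i=0$ by Lemma~\ref{l:src}. The pair $\bs v^\sharp=(v-P,\dot v)$ solves \eqref{lin} with $\|\xi\|_{L^1}\ls m$ and with forcing $O(\ka\te m)$ in $Y$. For $k=2$ this is Lemma~\ref{l:src}, and for $k=3$ it follows from Step 2 and \eqref{F2}.

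By \eqref{mor} and \eqref{en}, $\|\bs v^\sharp\|_X\ls m$ and $\osc_I\JJ(\bs v^\sharp)\ls\ka\te m^2$. Since $\bs v^\sharp(t)\to0$, summing with \eqref{sum} gives $\JJ(\bs v^\sharp)\ls\ka m^2$. Moreover $\ang{v\mid Z_\umu}=-\ang{K_\la g\mid Z_\umu}=O(\ka m)$. So \eqref{Jc} gives $\|\bs v\|_{L^\infty\HH}\ls\ka^{1/2}m$. Applying \eqref{mor} to $\bs v$, we get
\[
\|\bs v\|_X\ls\ka^{1/2}m+\ka\te\eps\ls\ka^{1/2}m .
\]
One such step for $k=2$, and five for $k=3$, give $\|\bs v\|_X\ls\ka^{1/2}\te\eps$.

The last estimate now follows from \eqref{b2}, $b(n)<0$ and \eqref{mod2}.
\end{proof}

\begin{prop}\label{p:ex}
For $k=2$ there is a two-bubble in forward time.
\end{prop}

\begin{proof}
We follow the compactness scheme of \cite{J}. Fix a small $\la_0>0$ and let $\ell_*\ll\la_0$. Take the data $(Q_{\ell_*}-Q,\beta_*y_{\underline{\ell_*}})$ at $t=0$, where $\beta_*\simeq\ell_*$ is chosen to make the energy $2\E(\bs Q)$. Then $b(0)=-\beta_*$. Let $(-t_*,0]$ be the maximal interval on which the solution exists and \eqref{dec} holds with $\la<\la_0$ and $\frac12<\mu<2$.

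As in Step 1 above, \eqref{b'} and $|b|+|\la'|\ls\la$ show that $\Sigma(t):=\ell_*+\int_t^0\la\simeq\la(t)$. Hence $\Sigma'\simeq-\Sigma$, $t_*<\infty$ and $|\mu-1|\ls\la_0$. Lemma~\ref{l:src} and \eqref{nl} bound the $L^3L^6$ norm, so the solution extends to $-t_*$. By Lemma~\ref{l:apriori}, the only possibility is $\la(-t_*)=\la_0$. Translating time by $t_*$, we have
\[
C^{-1}\la_0e^{-Ct}\le\la(t)\le C\la_0e^{-t/C},\qquad\|\bs g(t)\|_\HH\le C\la(t)\qquad(0\le t\le t_*),
\]
and $t_*\to\infty$ as $\ell_*\to0$.

Along a subsequence, $\la$ and $\mu$ converge locally uniformly, and $u$ converges weakly in the energy space and locally uniformly in $r>0$. The limit solves \eqref{wm} in distributions on $[0,\infty)$ and inherits the local $L^3L^6$ bounds. Thus $r^{-2}(f(u)-k^2u)\in L^1_{\rm loc}L^2$, and the limit is a strong solution. It also inherits the displayed bounds, so it is a two-bubble.
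\end{proof}

\subsection{The class $k=1$}
Here $I_n=[2^{-n-1},2^{-n}]$, and the bound $\sum_{j\ge n}\te_j\eps_j^\alpha\ls\eps_n^\alpha$ of \eqref{sum} is immediate. Put $\beta(t)=8\int_0^ta$, so that $|\beta|\ls t^\nu$.

\begin{prop}\label{p:B}
Let $\bs u$ satisfy \eqref{bub}. On $I_n$, for $n$ large,
\[
\|\bs v\|_X\ls\eps,\qquad\|v\|_X\ls\ka^{1/2}\eps,\qquad\|\la'\|_{L^2}\ls\tau^{1/2}\ka\eps .
\]
Moreover,
\begin{equation}\label{rate}
\la(t)=\int_0^t\frac{\beta(s)\,ds}{4\nu|\log s|}+o\Big(\frac{t^{\nu+1}}{|\log t|}\Big).
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: the size of $\bs v$.} Let $d(t)=|\la'|+|\ang{\dot g\mid(\La_0y)_\ula}|+\ka\|\bs g\|_\HH$. Since $T$ is an isometry of $L^2$, the pairing equals $\ang{\dot v\mid(T\La_0y)_\ula}$. Both $\phi$ and $T\La_0y$ have type $z$. By \eqref{mod}, \eqref{type} and Lemma~\ref{l:src},
\[
\|d\|_{L^2}\ls\tau^{1/2}(\eta L\eps+\ka L^{1/2}\eps)\ls\tau^{1/2}\eps .
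\]
The second bound in Lemma~\ref{l:map}(b) gives $\||T'_\la\bs g|\|_{L^2(r\ge R)}\ls\ka d$. So, by \eqref{split},
\[
\|\bs F^1\|_Y\ls\ell^{-1}\big(\eta\tau^{1/2}L^{1/2}\eps\|d\|_{L^2}+\ka\|d\|_{L^2}^2\big)\ls\eps .
\]
With Lemma~\ref{l:src} we get $\|\bs F\|_Y\ls\eps$, and \eqref{en} gives $\osc_I\JJ(\bs v)\ls\eps\|\bs v\|_X$.

Let $m_n=\sup_{j\ge n}\|\bs v\|_{X(I_j)}$, which is finite. Since $\bs v(t)\to0$ as $t\to0$, summation yields $\|\bs v\|_{L^\infty(I_j;\HH)}^2\ls m_n\eps_n$ for $j\ge n$. By \eqref{mor}, $m_n^2\ls m_n\eps_n+\eps_n^2$. Thus $\|\bs v\|_X\ls\eps$. Returning to \eqref{mod}, \eqref{type} and Lemma~\ref{l:src}, we obtain
\[
\|\la'\|_{L^2}\ls\tau^{1/2}\ka\eps,\qquad\|\bs F^1\|_Y+\|\bs F^2\|_Y\ls\ka\eps .
\]

\emph{Step 2: the tail of $F^0$.} Let $P=\beta(1-\zeta_t)z_\ula$, where $\zeta_t=\zeta(r/t)$. For $r\ge R$ we have $z_\ula\ls(rL)^{-1}$. Hence $\|P\|_{L^\infty L^2}\ls\eps$ and $\|P\|_{L^1H}\ls\tau^\nu/L=\ka\eps$. Next,
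\[
F^0-\p_tP=-a\big((T\Xi)_\ula+8(1-\zeta_t)z_\ula\big)-\frac\beta t(\La\zeta)_tz_\ula+\beta\frac{\la'}\la(1-\zeta_t)(\La_0z)_\ula .
\]
The first two terms are $O(\tau^{\nu-1})$ in $L^2$. For $r\ge R$ they are bounded by
\[
C\tau^{\nu-1}\big((rL)^{-1}\mathbf 1_{r\le4\tau}+\ell^2r^{-3}\big).
\]
Using the dyadic part of the $Y$ norm for the first summand, we see that they are $O(\tau^\nu/L)$ in $Y$. The last term is $O(\tau^\nu\ka^3)$ in $L^1L^2$, because $\|\la'/\la\|_{L^1}\ls1$.

So $\bs v^\sharp=(v,\dot v-P)$ solves \eqref{lin} with forcing $O(\ka\eps)$ in $Y$. By \eqref{mor} and \eqref{en}, $\|\bs v^\sharp\|_X\ls\eps$ and $\osc_I\JJ(\bs v^\sharp)\ls\ka\eps^2$. Summing over windows and using \eqref{mor} again gives $\|\bs v^\sharp\|_X\ls\ka^{1/2}\eps$.

\emph{Step 3: the rate.} By \eqref{mod}, $\la'=\ang{P\mid\phi_\ula}+\ang{\dot v^\sharp\mid\phi_\ula}+O(\eps^2)$. By \eqref{type}, the last two terms are $O(\ka^{1/2}\ell)$ in $L^1(I)$. The first is $\beta$ times a number between $1/N(2t/\la)$ and $1/N(t/\la)$, and this number is $(1+o(1))/(4\nu|\log t|)$. Integrating from $0$ gives \eqref{rate}.
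\end{proof}

\section{The proof of uniqueness}

\subsection{The difference of two solutions}
In Case B, let $\bs u_1,\bs u_2$ satisfy \eqref{bub} with the same $\bs u^*$. We use the dyadic windows $I_n$ for $n\ge n_0$, with $n_0$ large.

In Case A, let $\bs u_1,\bs u_2$ be as in Proposition~\ref{p:A}. Translate each in time so that $\la_1(0)=\la_2(0)=\ell_0$, with $\ell_0$ small. We use the windows $I_n=[n,n+1]$ for $n\ge n_0:=0$. Integrating $\la_i'=-\rho_k\la_i^{k/2}(1+O(\la_i^{1/8}))$ gives $\la_2/\la_1=1+O(\ell_0^{1/8})$ on $[0,\infty)$.

Below, $o(1)$ tends to zero as $n_0\to\infty$ in Case B, or as $\ell_0\to0$ in Case A, uniformly in $n\ge n_0$. For any quantity $x$ write $\de x=x_2-x_1$. Let $\bs h=\de\bs v$, and on each window put
\[
D=\|\bs h\|_X+\sup_I\Big(\frac\eps\ell|\de\la|+\frac\eps{\ell^{1/2}}|\de\mu|+|\de b|\Big).
\]
Propositions~\ref{p:A} and \ref{p:B} give $D\ls\eps$. They also give, for each of the two solutions,
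\begin{equation}\label{known}
\|\bs v\|_X\ls\eps,\qquad\|v\|_X\ls\ka^{1/2}\te\eps,\qquad\|\la'\|_{L^2}\ls\tau^{1/2}L^{-1/2}\eps .
\end{equation}
We estimate differences by the product rule and the mean value theorem in $(\log\la,\mu)$. Varying a parameter costs a factor $|\de\la|/\ell+|\de\mu|\ls D/\eps$. For example, \eqref{rec} and Lemma~\ref{l:map}(a) give
\begin{equation}\label{dg}
\|\de g\|_X+\|\de\dot g\|_{L^\infty L^2}\ls D .
\end{equation}

\begin{lem}\label{l:diff}
In Case A,
\begin{equation}\label{dA}
|\de(\la'-b)|+|\de\mu'|\ls\|\bs h\|_{L^\infty\HH}+\ka^{1/2}D,\qquad|\ang{h\mid Z_{\underline{\mu_1}}}|\ls\ka D .
\end{equation}
In Case B,
\begin{equation}\label{dB}
\|\de\la'\|_{L^2}\ls\tau^{1/2}\ka\big(\|\bs h\|_X+\ka^2D\big).
\end{equation}
In both cases $\bs h$ solves \eqref{lin} with parameters $\la_1,\mu_1$, with $\xi=-\de\mu'$, and with forcing $O(\ka^{1/2}\te D)$ in $Y$.
\end{lem}

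\begin{proof}
Take the difference of \eqref{mod}, using $|\de\gamma_i|\ls D$. In Case A, varying the parameters in the pairings with $\dot v$ costs $(D/\eps)\|\dot v\|_{L^2}\ls\ka^{1/2}D$. This gives the first bound in \eqref{dA}. The second follows from $\ang{v\mid Z_\umu}=-\ang{K_\la g\mid Z_\umu}$, Lemma~\ref{l:map}(c) and $|\de\mu|\|v\|_H\ls\ell^{1/2}D$. In Case B,
\[
|\de\la'|\ls|\ang{\dot h\mid\phi_{\underline{\la_1}}}|+|\ang{\dot v_2\mid\de(\phi_\ula)}|+\eps D .
\]
Since $\La_0\phi$ has type $z/N$, \eqref{type} gives \eqref{dB}. In both cases $\|\de\la'\|_{L^2}\ls\tau^{1/2}L^{-1/2}D$.

The forcing in the equation for $\bs h$ is
\[
\big({-}\mu_2'\de(y_\umu),\ -r^{-2}\de(\Omega_\la)v_2-\de(V_\mu)v_2+\de F^0\big)+\de\bs F^1+\de\bs F^2 .
\]
We estimate each term.

\emph{The critical term.} By Lemma~\ref{l:T}, $|\de(\Omega_\la)|\ls(D/\eps)\min\big((r/\ell)^2,\log^{-2}(2+r/\ell)\big)$. The last factor is summable over dyadic $r$. Hence, by \eqref{known},
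\[
\|r^{-2}\de(\Omega_\la)v_2\|_Y\ls\frac D\eps\|r^{-3/2}v_2\|_{L^2L^2}\ls\ka^{1/2}\te D .
\]

\emph{The outer bubble.} In Case A, the terms $\mu_2'\de(y_\umu)$ and $\de(V_\mu)v_2$ are bounded in $L^1\HH$ by $C\sup_I|\de\mu|\,\|\bs v_2\|_X\ls\ka^{1/2}\te D$.

\emph{The term $\de F^0$.} We have $\la\p_\la F^0=-a\la^{k-1}((k-1-\La_0)T\Xi)_\ula$, and $(k-1-\La_0)T\Xi$ has type $z/N$. In Case B the function $a$ is the same for both solutions, and in Case A we have $N\simeq1$ for $r\ge1$. So \eqref{type} gives $\|\de F^0\|_Y\ls\ka L^{-1}\te L^{1/2}D$.

\emph{The term $\de\bs F^1$.} By Lemma~\ref{l:map}(b), \eqref{type} and \eqref{dg},
\[
\|\de\bs F^1\|_Y\ls\ka\tau^{1/2}\ell^{-1}\Big(\eps\|\de\la'\|_{L^2}+D\max_i\|\la_i'\|_{L^2}\Big)\ls\ka\te D .
\]

\emph{The term $\de\bs F^2$.} The bounds for $\RR_0$, $\RR_1$ and the terms containing $K_\la$ in the proof of Lemma~\ref{l:src} persist under $\la\p_\la$ and $\p_\mu$. With $\bar g=|g_1|+|g_2|$, we also have
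\[
|\de\RR_2|\ls r^{-2}\big((r/\ell)^{1/2}\bar g+\bar g^2\big)\big(|\de g|+\bar gD/\eps\big).
\]
Using \eqref{nl}, \eqref{dg}, \eqref{dA} and the $L^2$ bounds for $T_\la$ and $T_\la'$, we get $\|\de\bs F^2\|_Y\ls\ka^2\te D$.
\end{proof}

\begin{prop}\label{p:eq}
If $n_0$ is large enough in Case B, or $\ell_0$ is small enough in Case A, then $\bs u_1=\bs u_2$.
\end{prop}

\begin{proof}
Let $M=\sup_{n\ge n_0}\eps_n^{-1/2}D_n$. This is finite because $D\ls\eps$. We show that each part of $D$ is $o(1)M\eps^{1/2}$.

By Lemma~\ref{l:diff} and \eqref{en}, $\osc_I\JJ(\bs h)\ls\ka^{1/2}\te D^2$. Since $\bs h$ tends to zero at the final time, \eqref{sum} gives $\JJ(\bs h)\ls\ka^{1/2}M^2\eps$. Then \eqref{Jc}, \eqref{mor} and \eqref{dA} yield
\begin{equation}\label{h}
\|\bs h\|_X\ls\ka^{1/4}M\eps^{1/2}.
\end{equation}

\emph{Case B.} We have $\tau\ka=\ell/\eps$. By \eqref{dB} and \eqref{h}, $\|\de\la'\|_{L^1(I)}\le o(1)M\eps^{1/2}\ell/\eps$. Since $\de\la\to0$ as $t\to0$, summing the geometric series gives $(\eps/\ell)|\de\la|\le o(1)M\eps^{1/2}$.

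\emph{Case A.} By \eqref{dA}, $|\de\mu'|\ls M\eps^{1/2}=M\te\ell^{1-k/4}$. Since $\de\mu\to0$, \eqref{sum} gives $|\de\mu|\ls M\ell^{1-k/4}$. Thus $\eps\ell^{-1/2}|\de\mu|\ls\ell^{1/2}M\eps^{1/2}$.

Next take the difference of \eqref{b2}. We have $|\de\|\dot v\|_{L^2}^2|+|\de\mathcal Q|\ls\ka^{1/2}\eps D$ by Proposition~\ref{p:A} and \eqref{dg}. The terms coming from $\de\mu$, $\mu-1$, $e$ and $\mathcal F_0$ are $O(\ell^{1/2}\eps D)$. Therefore
\[
(b_1+b_2)\de b=\rho_k^2\,\de(\la^k)+o(1)\eps D .
\]
Recall that $b_1$, $b_2$ and $\la_1'$ all equal $-\rho_k\la_1^{k/2}(1+o(1))$. So
\begin{equation}\label{db}
\de b=\frac k2\frac{\la_1'}{\la_1}\de\la+o(1)D .
\end{equation}
Together with \eqref{dA} and \eqref{h}, this gives $|(\la_1^{-k/2}\de\la)'|\le o(1)M\la_1^{-k/4}$. We integrate from $t=0$, where $\de\la=0$. Since $\la_1'\simeq-\la_1^{k/2}$ and $3k/4>1$,
\[
|\de\la(t)|\le o(1)M\la_1(t)^{k/2}\int_{\la_1(t)}^{\ell_0}x^{-3k/4}\,dx\le o(1)M\la_1(t)^{1-k/4}.
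\]
Thus $(\eps/\ell)|\de\la|\le o(1)M\eps^{1/2}$. By \eqref{db}, the same bound holds for $|\de b|$.

In both cases $M\le o(1)M$, so $M=0$. By \eqref{dec} and \eqref{rec}, $\bs u_1=\bs u_2$.
\end{proof}

\subsection{The proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{t:rad}]
This is Case B of Proposition~\ref{p:eq}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:main} and \ref{t:class}]
For $k\ge4$, Theorem~\ref{t:main} is \cite[Theorem 1.1]{JL3}. For $k=1,2,3$, a two-bubble exists by \cite{R}, Proposition~\ref{p:ex} and \cite{J}, respectively. By Theorem~\ref{t:old}, any two-bubble in forward time exists for all negative times. After a change of sign and a rescaling, it has sign $+$ and $\mu_0=1$.

If $k=2,3$, Proposition~\ref{p:eq} shows that any two such solutions agree up to time translation. Integrating the equation for $\la'$ in Proposition~\ref{p:A} gives $\la/\la_c\to1$, after a time translation if $k=2$.

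If $k=1$, translate the blow-up time to $0$ and reverse time. By Theorem~\ref{t:old}, \eqref{bub} holds with $u^*=-Q$ and $\nu=1$. This $u^*$ satisfies the hypotheses of Theorem~\ref{t:rad} with $a=1$, so the solution is unique. Since $\beta(t)=8t$, \eqref{rate} gives $\la(t)=(1+o(1))t^2/|\log t|$.

Theorem~\ref{t:class} follows from Theorems~\ref{t:old} and \ref{t:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:rad}]
Existence and the rate in \eqref{bub} are given by \cite[Theorem 1.1]{JLR}. It remains to check the hypotheses of Theorem~\ref{t:rad} for the solution $\bs u^*$ with data $\bs u_0^*$.

For small $\tau$, the function $W(t,x)=\tau^{-\nu}|x|^{-1}u^*(\tau t,\tau|x|)$ on $\R^{1+4}$ solves
\[
(\p_t^2-\Delta_{\R^4})W=\tau^{2\nu}\Theta(\tau^{2\nu}|x|^2W^2)W^3,\qquad\Theta(s^2)=\frac{2s-\sin2s}{2s^3},
\]
and $\Theta$ is entire. By the derivative bounds, the data of $W$ are bounded in $H^3\times H^2(|x|\le3)$ uniformly in $\tau$. The $H^3$ local theory and finite speed of propagation bound $(W,\p_tW)(t)$ in $H^3\times H^2(|x|\le1)$ for $0\le t\le1$, uniformly for small $\tau$.

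Now use the embedding $H^3(\R^4)\subset C^{1/2}$. Taking $\tau=t$ gives \eqref{rad} and $|a(t)|\ls t^{\nu-1}$, with $\sigma=\frac12$ and $a(t)=-\frac12\lim_{r\to0}u^*(t,r)/r$. Taking $\tau=\max(t,r)$ gives $|u^*|\ls r$ for small $t$ and $r$. For larger $r$ this holds because $u^*$ is bounded.
\end{proof}

\begin{thebibliography}{99}
\bibitem{CKLS} R. C\^ote, C. Kenig, A. Lawrie, W. Schlag, Characterization of large energy solutions of the equivariant wave map problem: I, \emph{Amer. J. Math.} 137 (2015).
\bibitem{D} P. Deift, Applications of a commutation formula, \emph{Duke Math. J.} 45 (1978).
\bibitem{DKMM} T. Duyckaerts, C. Kenig, Y. Martel, F. Merle, Soliton resolution for critical co-rotational wave maps and radial cubic wave equation, \emph{Comm. Math. Phys.} 391 (2022).
\bibitem{GT} F. Gesztesy, G. Teschl, On the double commutation method, \emph{Proc. Amer. Math. Soc.} 124 (1996).
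\bibitem{HK} S. Hwang, K. Kim, Construction of infinite time bubble tower solutions to critical wave maps equation, arXiv:2603.01793.
\bibitem{J} J. Jendrej, Construction of two-bubble solutions for energy-critical wave equations, \emph{Amer. J. Math.} 141 (2019).
\bibitem{JKL} J. Jendrej, M. Kowalczyk, A. Lawrie, Dynamics of strongly interacting kink-antikink pairs for scalar fields on a line, \emph{Duke Math. J.} 171 (2022).
\bibitem{JK} J. Jendrej, J. Krieger, Concentric bubbles concentrating in finite time for the energy critical wave maps equation, arXiv:2501.08396.
\bibitem{JL1} J. Jendrej, A. Lawrie, Two-bubble dynamics for threshold solutions to the wave maps equation, \emph{Invent. Math.} 213 (2018); arXiv:1706.00089.
\bibitem{JL2} J. Jendrej, A. Lawrie, An asymptotic expansion of two-bubble wave maps in high equivariance classes, \emph{Anal. PDE} 15 (2022).
\bibitem{JL3} J. Jendrej, A. Lawrie, Uniqueness of two-bubble wave maps in high equivariance classes, \emph{Comm. Pure Appl. Math.}, doi:10.1002/cpa.22046; arXiv:2003.05835.
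\bibitem{JL4} J. Jendrej, A. Lawrie, Soliton resolution for energy-critical wave maps in the equivariant case, \emph{J. Amer. Math. Soc.} 38 (2025).
\bibitem{JLR} J. Jendrej, A. Lawrie, C. Rodriguez, Dynamics of bubbling wave maps with prescribed radiation, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 55 (2022); arXiv:1908.08512.
\bibitem{KMM} M. Kowalczyk, Y. Martel, C. Mu\~noz, Soliton dynamics for the 1D NLKG equation with symmetry and in the absence of internal modes, \emph{J. Eur. Math. Soc.} 24 (2022).
\bibitem{KP} J. Krieger, J. M. Palacios, Long finite time bubble trees for two co-rotational wave maps, arXiv:2602.22825.
\bibitem{KST} J. Krieger, W. Schlag, D. Tataru, Renormalization and blow up for charge one equivariant critical wave maps, \emph{Invent. Math.} 171 (2008).
\bibitem{MS} J. Metcalfe, C. Sogge, Long-time existence of quasilinear wave equations exterior to star-shaped obstacles via energy methods, \emph{SIAM J. Math. Anal.} 38 (2006).
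\bibitem{PP} J. M. Palacios, F. Pusateri, Local energy control in the presence of a zero-energy resonance, arXiv:2401.02623.
\bibitem{RR} P. Rapha\"el, I. Rodnianski, Stable blow up dynamics for the critical co-rotational wave maps and equivariant Yang--Mills problems, \emph{Publ. Math. IH\'ES} 115 (2012).
\bibitem{RS} I. Rodnianski, J. Sterbenz, On the formation of singularities in the critical $O(3)$ $\sigma$-model, \emph{Ann. of Math.} 172 (2010).
\bibitem{R} C. Rodriguez, Threshold dynamics for corotational wave maps, \emph{Anal. PDE} 14 (2021); arXiv:1809.01745.
\end{thebibliography}
\end{document}
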